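\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\C{\mathbb C}
\let\pa=\partial
\let\al=\alpha
\let\la=\lambda
\def\bg{\mathbf g}
\def\bb{\bar\beta}
\def\HH{\mathcal H}
\def\MM{\mathcal M}
\def\EE{\mathcal E}
\def\XX{\mathcal X}
\def\OO{\mathscr O}
\def\LL{\mathscr L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Oscillatory vacuum singularities without symmetry]
{On oscillatory singularities without symmetry for the Einstein vacuum equations}
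\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein vacuum equations in $1+3$ dimensions near a spacelike singularity. For almost every orbit of the Belinski--Khalatnikov--Lifshitz map, we construct smooth solutions without Killing fields which pass through the infinite sequence of Kasner epochs given by a tail of that orbit, and whose curvature is unbounded. The solutions are local in space and are built from freely chosen analytic functions of three variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Einstein vacuum equations
\begin{equation}\label{Eq.E}
\Ric(\bg)=0
\end{equation}
for a Lorentzian metric in four dimensions. The simplest singular solutions are the Kasner metrics $-dt^2+\sum_at^{2p^a}(dx^a)^2$, where $\sum p^a=\sum(p^a)^2=1$. Up to their order, the exponents are
\[(p^1,p^2,p^3)=\frac{(-u,\,1+u,\,u+u^2)}{1+u+u^2},\qquad u\in[1,\infty].\]
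Belinski, Khalatnikov and Lifshitz (BKL) \cite{BKL1,BKL2} predicted that a solution without symmetry typically approaches a spacelike singularity in the following way. At each point of space it goes through infinitely many epochs in which it is close to a Kasner metric. The epochs are separated by short bounces, and each bounce changes $u$ by
\begin{equation}\label{Eq.BKL}
u\mapsto u-1\quad(u\geq2),\qquad u\mapsto 1/(u-1)\quad(1<u<2).
\end{equation}
The rigorous results can be sorted by the number of bounces.
\begin{itemize}
\item \emph{No bounce.} Vacuum solutions without symmetry whose exponents converge were constructed in the smooth class by Fournodavlos and Luk \cite{FL}.
\item \emph{One bounce.} Li \cite{Li} proved that a bounce occurs for a class of inhomogeneous solutions with Gowdy symmetry.
\item \emph{Infinitely many bounces.} For spatially homogeneous metrics, such as Misner's Mixmaster universe \cite{Misner}, equation \eqref{Eq.E} is an ODE. Ringstr\"om \cite{Ringstrom} proved that generic Bianchi IX solutions oscillate. Solutions which follow prescribed orbits of \eqref{Eq.BKL} were obtained in \cite{Beguin,LHWG,RT,BD}.
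\end{itemize}
Berger and Moncrief \cite{BM} applied a solution generating transformation to the Mixmaster universe and found inhomogeneous oscillatory solutions. These keep a Killing field and form a finite-dimensional family. Without symmetry, the evidence for oscillation that we know of is formal \cite{BKL2,DHN,DdB,HUR} or numerical \cite{Garfinkle}. To our knowledge, it has been open whether any solution of \eqref{Eq.E} without symmetry has an oscillatory singularity. We prove that such solutions exist.

\subsection{Main results}

The sequence of epochs is encoded by the cosmological billiard \cite{DHN}. For $\beta\in\R^3$, let
\[G(\beta,\beta)=\sum_a(\beta^a)^2-\Big(\sum_a\beta^a\Big)^2,\qquad
\al_0=2\beta^1,\quad\al_1=\beta^2-\beta^1,\quad\al_2=\beta^3-\beta^2.\]
The form $G$ is Lorentzian. With $\al^\sharp=G^{-1}\al$ we have $\al_j(\al_j^\sharp)=2$, so the reflection in the wall $\al_j=0$ is $R_j\beta=\beta-\al_j(\beta)\al_j^\sharp$.

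A \emph{trajectory} is a continuous, piecewise affine curve $\bb(\tau)$, defined for large $\tau$, in the chamber $\{\al_0,\al_1,\al_2\geq0\}$. Its velocity is null, it is reflected at the walls, and it is normalized by $G(\bb,\bb)=-\tau$. We call it \emph{admissible} if, as $\tau\to\infty$,
\begin{equation}\label{Eq.adm}
\min_{i\neq j}(\al_i+\al_j)(\bb(\tau))\geq\tau^{1/2-o(1)},\qquad
\limsup\,\tau^{-1/2}\min_j\al_j(\bb(\tau))>0.
\end{equation}
Almost every trajectory is admissible (Lemma \ref{Lem.ae}).

Let $\tau_k$ be the collision times, let $w_k$ be the velocity on $(\tau_k,\tau_{k+1})$, and let $p_k=w_k/\sum_aw_k^a$. Then $p_k$ is a triple of Kasner exponents. The reflections $R_1,R_2$ permute the exponents, while
\[R_0w=(-w^1,\,w^2+2w^1,\,w^3+2w^1)\]
induces \eqref{Eq.BKL}. We call $\tau$ a \emph{Kasner time} if $|\tau-\tau_k|\geq\tau^{19/20}$ for all $k$. For an admissible trajectory, such times fill a proportion $1-o(1)$ of $(\tau_k,\tau_{k+1})$, and the wall $\al_0=0$ is hit infinitely often (Lemma \ref{Lem.billiard}).

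Next we describe the data at the singularity. Given functions $n=(n_1,n_2,n_3)$ on a subset of $\R^3$, let
\begin{equation}\label{Eq.theta}
\theta^1=dx^1+n_1dx^2+n_3dx^3,\qquad\theta^2=dx^2+n_2dx^3,\qquad\theta^3=dx^3.
\end{equation}
Let $e_a$ be the dual frame, and define $W_0$ by $\theta^1\wedge d\theta^1=W_0\,dx^1\wedge dx^2\wedge dx^3$. By \emph{asymptotic data} on a ball $B\subset\R^3$ we mean real-analytic functions $n,P_{12},P_{13},P_{23},c$ near $\bar B$ such that $c>0$, the product $W_0P_{12}P_{23}$ has no zero, and
\begin{equation}\label{Eq.constraint}
\sum_{a<b}P_{ab}\,d\theta^a(e_i,e_b)-\sum_{b>i}\dv(P_{ib}e_b)=c\,e_i(c),\qquad i=1,2,3.
\end{equation}
Here $\dv$ is the Euclidean divergence. The equation for $i=3$ reads $-W_0P_{12}=c\,e_3(c)$, so the vector field $S=e_3/e_3(c)$ is well defined. We call the data \emph{asymmetric} if
\begin{equation}\label{Eq.asym}
dc\wedge d(\dv S)\wedge d\big(S(\dv S)\big)\not\equiv0.
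\end{equation}

\begin{theorem}\label{Thm.main}
Fix an admissible trajectory, asymptotic data on a ball $B$, and a smaller concentric ball $B'$. Then there is a smooth solution $\bg$ of \eqref{Eq.E} on $(\tau_*,\infty)\times B'$, for some $\tau_*$, whose slices $\{\tau=\mathrm{const}\}$ are spacelike and which has the following properties.
\begin{enumerate}[(i)]
\item The induced metric is $\sum_ae^{-2\beta^a}\theta^a_\tau\otimes\theta^a_\tau$, where $\theta_\tau^a$ has the form \eqref{Eq.theta} and $|\beta-c\bb|\leq\tau^{o(1)}$. Along Kasner times, $\theta_\tau^a\to\theta^a$ in $C^\infty$.
\item At Kasner times in $(\tau_k,\tau_{k+1})$, the Weingarten map of the slice, divided by its trace, has eigenvalues $p_k^a+O(\exp(-\tau^{1/4}))$, uniformly on $B'$.
\item Timelike curves have uniformly bounded length. Along a sequence of times tending to infinity, $\inf_{B'}\Riem_{\mu\nu\kappa\la}\Riem^{\mu\nu\kappa\la}\to+\infty$.
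\item If the data are asymmetric, then $\bg$ has no nonzero Killing field on $(\tau',\infty)\times B''$, for any $\tau'\geq\tau_*$ and any ball $B''\subset B'$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cor.main}
For Lebesgue almost every $u>1$, there is a smooth vacuum spacetime without Killing fields which has a curvature singularity with the following property. At every point of space there are infinitely many Kasner epochs, and their parameters form a tail of the orbit of $u$ under \eqref{Eq.BKL}.
\end{corollary}

We add some comments on these statements.
\begin{enumerate}[1.]
\item Near a point, the four functions $n_1,n_2,n_3,c$ can be chosen freely, subject to open conditions (Lemma \ref{Lem.data}).
\item By the ergodicity of the Gauss map, almost every orbit of \eqref{Eq.BKL} is dense in $[1,\infty)$. The corollary therefore covers the chaotic sequences of epochs, which come arbitrarily close to the flat Kasner metric.
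\item We do not prove the BKL conjecture, which is a statement about generic solutions. In our solutions all points of space follow the same orbit of \eqref{Eq.BKL}, whereas the orbit is expected to depend on the point in general. We make no claim of stability. The condition $W_0P_{12}P_{23}\neq0$ excludes spikes.
\item The result is local in space. Since $e_3(c)\neq0$, data of this form do not exist on a closed manifold.
\end{enumerate}

Our strategy is the one by which Shao, Wei and Zhang \cite{SWZ} proved blow-up for the supercritical defocusing wave equation. They start from a singular solution of a reduced system, which omits terms that are small near the singularity. They correct it repeatedly by inverting the linearized reduced operator, and assemble the corrections with cutoffs in time. The remaining error is so small that a crude energy estimate, run backward from the singularity, gives an exact solution. The leading order term is never required to be stable, and this is why the strategy suits a chaotic problem.

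In our case the reduced system changes at every bounce, and the passage through a bounce loses derivatives. Moreover, for a typical trajectory one correction gains only $\exp(-\tau^{1/2-o(1)})$, while the energy estimate loses $\exp(\tau^{1/2+o(1)})$. We deal with these points by working in thin complex neighborhoods of $B$, and by making about $\tau$ corrections at time $\tau$.

\subsection{Singularities in related settings}

Non-oscillatory singularities were constructed by Fuchsian methods in Gowdy symmetry \cite{KR}, and without symmetry in the presence of a scalar field \cite{AR}. Their stability in the subcritical regime was proved in \cite{FRS}. Approximation to high order followed by a backward energy estimate was applied to \eqref{Eq.E} in \cite{FL}. For dispersive equations, solving backward from a blow-up time goes back at least to \cite{Merle}.

The Iwasawa variables and the dominant walls used below come from Damour, Henneaux and Nicolai \cite{DHN}. Damour and de Buyl \cite{DdB} proposed, at a formal level, to parametrize oscillatory solutions by an asymptotic system with asymptotic constraints, and \eqref{Eq.constraint} is a version of their momentum constraint. Formal expansions for a single inhomogeneous bounce are studied in \cite{RT2}.

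\subsection{Notations and conventions}
\begin{itemize}
\item A dot denotes $\pa_\tau$. Estimates are asserted for large $\tau$ or $k$, uniformly in $x$. Constants may depend on the trajectory, the data and the number of derivatives.
\item The wall hit at time $\tau_k$ is $\al_{j(k)}=0$, and $\nu_k=\al_{j(k)}(w_k)=-\al_{j(k)}(w_{k-1})>0$. We put $s_k=(\tau_k+\tau_{k+1})/2$ and $I_k=[s_{k-1},s_k]$. Since $w_k$ is null, its Euclidean length is $|w_k|=\sum_aw_k^a$.
\item $D_r$ is the open $r$-neighborhood of $\bar B$ in $\C^3$, and $\|\cdot\|_r$ is the supremum norm on $D_r$. All holomorphic functions are real at real points.
\item A smooth function of large $\tau$ and of $x\in\bar B$ is \emph{tempered} if each of its derivatives is bounded by some power of $\tau$. It belongs to $\OO_a$ if each of its derivatives is $O(\exp(-\tau^{a'}))$ for all $a'<a$. Derivatives of order zero are included.
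\item $\omega(\tau)=\exp(-\tau^{2/5})$.
\end{itemize}

\section{Roadmap of the proof}

\subsection{The equations in Iwasawa variables}

A Riemannian metric on $B$ has a unique expression $g=\sum_ae^{-2\beta^a}\theta^a\otimes\theta^a$ with $\theta^a$ as in \eqref{Eq.theta}. From now on $n$, $\theta^a$ and $P_{ab}$ denote unknowns. Let $\varpi^{ij}$ be the ADM momentum density, and let $\Pi^i{}_j=2\varpi^{il}g_{lj}$ and $\Pi^b_a=\theta^b(\Pi e_a)$. We put $\pi_a=-\Pi^a_a$ and, for $a<b$, $P_{ab}=\Pi^b_a$. The symmetry of $\varpi$ gives $\Pi^a_b=e^{-2(\beta^b-\beta^a)}P_{ab}$. Moreover,
\[\varpi^{ij}\delta g_{ij}=\pi\cdot\delta\beta+\sum_{a<b}P_{ab}\,\delta\theta^a(e_b)=\pi\cdot\delta\beta+m\cdot\delta n,\]
where $m=(P_{12}-n_2P_{13},P_{23},P_{13})$. Thus $Z=(\beta,\pi,X)$, with $X=(n,m)$, is a set of canonical variables. We write $X_\infty$ for the value of $X$ given by the asymptotic data.

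The Hamiltonian constraint, taken as a density of weight two, and the momentum constraint are defined by
\[\HH=\tfrac14\big(\tr\Pi^2-\tfrac12(\tr\Pi)^2\big)-(\det g)R(g),\qquad
\int\MM_iY^i\,dx=\int\varpi^{ij}(\mathcal L_Yg)_{ij}\,dx\]
for compactly supported $Y$. Since $(\mathcal L_Y\theta^a)(e_b)=e_b(\theta^a(Y))+d\theta^a(Y,e_b)$, we have
\begin{equation}\label{Eq.M}
\MM(e_i)=\sum_{a,b}\Pi^b_a\,d\theta^a(e_i,e_b)-\sum_b\dv(\Pi^b_ie_b)+\pi\cdot e_i(\beta).
\end{equation}

Let $E_a=e^{\beta^a}e_a$, $[E_a,E_b]=\gamma_{ab}^dE_d$, and $N=\sqrt{\det g}=e^{-\sum\beta^a}$. If $a,b,d$ are distinct, then
\begin{equation}\label{Eq.gamma}
\begin{gathered}
NE_a=e^{-\beta^b-\beta^d}e_a,\qquad N\gamma_{ab}^d=-e^{-2\beta^d}d\theta^d(e_a,e_b),\\
N\gamma_{ab}^b=e^{-\beta^b-\beta^d}\big(e_a(\beta^b)-d\theta^b(e_a,e_b)\big).
\end{gathered}
\end{equation}
We insert this into the formula
\[R(g)=2\sum E_a\gamma_{ab}^b-\sum_a\Big(\sum_b\gamma_{ab}^b\Big)^2-\tfrac12\sum\gamma_{ab}^d\gamma_{ad}^b-\tfrac14\sum(\gamma_{ab}^d)^2\]
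and obtain, as in \cite{DHN},
\begin{equation}\label{Eq.H}
\HH=\tfrac14G^{-1}(\pi,\pi)+\tfrac12\sum_{j=0}^2W_j^2e^{-2\al_j(\beta)}+\sum_\la e^{-2\la(\beta)}F_\la,
\end{equation}
where
\[W_0=\pa_2n_3-\pa_3n_1+n_3\pa_1n_1-n_1\pa_1n_3,\quad W_1=P_{12}=m_1+n_2m_3,\quad W_2=P_{23}=m_2.\]
The $F_\la$ are polynomials in $Z$ and its spatial derivatives. The last sum runs over the \emph{subdominant} forms, which are $\beta^3-\beta^1$ and $\beta^a+\beta^b$ with $(a,b)\neq(1,1)$. In the chamber, each of them is at least $\al_i+\al_j$ for some $i\neq j$.

Let $\XX(Z)$ be the Hamiltonian vector field of $\int\HH\,dx$, and let $\EE(Z)=\dot Z-\XX(Z)$. If $\EE$, $\HH$ and $\MM$ vanish, then the ADM equations hold with lapse $N$ and zero shift, so $-N^2d\tau^2+g$ solves \eqref{Eq.E}. For any curve $Z(\tau)$ we have
\begin{equation}\label{Eq.Bianchi}
\dot\HH=\pa_i(q^{ij}\MM_j)+\HH'(Z)\EE,\qquad\dot\MM_i=\pa_i\HH+\MM_i'(Z)\EE,\qquad q^{ij}=N^2g^{ij},
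\end{equation}
where primes denote linearizations. These are the contracted Bianchi identities in the form of \cite{AY}. Indeed, the Poisson bracket of $\int f\HH$ and $\int\HH$ is $-\int q^{ij}\MM_j\pa_if$, and $\int\MM_iY^i$ generates the Lie derivative, which sends $\int\HH$ to $\int\HH\dv Y$.

\subsection{The leading order term}\label{Subsec.leading}

Our reduced systems keep only one wall. Fix $j$, write $\al=\al_j$ and $W=W_j$, and consider the Hamiltonian density $\frac14G^{-1}(\pi,\pi)+\frac12W^2e^{-2\al(\beta)}$. Its equations are
\begin{equation}\label{Eq.wall}
\dot\beta=\tfrac12G^{-1}\pi,\qquad\dot\pi=W^2e^{-2\al(\beta)}\al,\qquad\dot X=\mathcal V_j[X]\big(We^{-2\al(\beta)}\big).
\end{equation}
Here $\mathcal V_j[X](f)$ is the Hamiltonian vector field of $\int fW_j\,dx$ with $f$ held fixed. Its nonzero components are
\begin{align*}
j=0:&\quad\dot m_1=-\pa_3f+\pa_1(n_3f)+f\pa_1n_3,\quad\dot m_3=\pa_2f-\pa_1(n_1f)-f\pa_1n_1,\\
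j=1:&\quad\dot n_1=f,\quad\dot n_3=n_2f,\quad\dot m_2=-m_3f,\\
j=2:&\quad\dot n_2=f.
\end{align*}
We call these components of $X$ \emph{driven} and the others \emph{frozen}. In each case, $W_j$ and $\mathcal V_j$ depend only on the frozen components.

It follows that \eqref{Eq.wall} can be solved explicitly. Let $L^-(\tau,x)$ be affine in $\tau$, with null velocity and $\nu=-\al(\dot L^-)>0$. Let $X^-(x)$ satisfy $W=W_j(X^-)\neq0$. Put
\begin{equation}\label{Eq.bounce}
\begin{gathered}
\ell=\log\frac{|W|}{2\nu},\qquad\sigma=\ell-\al(L^-),\qquad
\beta=L^-+\tfrac12\log(1+e^{2\sigma})\,\al^\sharp,\\
\pi=2G\dot\beta,\qquad X=X^-+\mathcal V_j[X^-]\Big(\frac{\nu(1+\tanh\sigma)}W\Big).
\end{gathered}
\end{equation}
Then $\dot\sigma=\nu$ and $\al(\beta)=\ell+\log(2\cosh\sigma)$, so that
\begin{equation}\label{Eq.sech}
|W|e^{-\al(\beta)}=\nu\sech\sigma,\qquad\dot\beta=\dot L^-+\tfrac12\nu(1+\tanh\sigma)\al^\sharp.
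\end{equation}
Hence \eqref{Eq.wall} holds. The Hamiltonian density vanishes, because $G(\dot\beta,\dot\beta)=-\frac12\nu^2\sech^2\sigma$. As $\sigma\to\pm\infty$, this solution approaches $(L^\pm,2G\dot L^\pm,X^\pm)$ exponentially in $\sigma$, where
\begin{equation}\label{Eq.scatter}
L^+=R_jL^-+\ell\al^\sharp,\qquad X^-=X^+-\mathcal V_j[X^+]\big(2\nu/W_j(X^+)\big).
\end{equation}

Let $\bar L_k$ be the affine function which equals $\bb$ on $[\tau_k,\tau_{k+1}]$. We look for a chain of states
\[K_k=(L_k,\,2cGw_k,\,X_k(x)),\qquad L_k=c(x)\bar L_k(\tau)+d_k(x).\]

\begin{lemma}\label{Lem.chain}
There are $r_0>0$ and, for large $k$, holomorphic functions $X_k,d_k$ on $D_{r_0}$ such that \eqref{Eq.scatter}, with $j=j(k)$, takes $K_{k-1}$ to $K_k$. They satisfy
\[\|X_k-X_\infty\|_{r_0}+\|G(w_k,d_k)\|_{r_0}\leq\tau_k^{-1/2+o(1)},\qquad\|d_k\|_{r_0}\leq\tau_k^{o(1)}.\]
\end{lemma}

Let $Z^{(k)}$ be the solution \eqref{Eq.bounce} which joins $K_{k-1}$ to $K_k$, and let $\sigma_k$ be its function $\sigma$. We define $Z^0=Z^{(k)}$ on $[s_{k-1}+1,s_k-1]$. On $[s_k-1,s_k+1]$ we pass from $Z^{(k)}$ to $Z^{(k+1)}$ by a fixed smooth cutoff in $\tau-s_k$.

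\begin{proposition}\label{Prop.leading}
The function $Z^0(\tau,\cdot)$ is holomorphic on $D_{1/\tau}$. On this set all its derivatives are bounded by powers of $\tau$, and $|\beta^0-c\bb|\leq\tau^{o(1)}$. The following functions are $O(\omega)$ there, together with each of their derivatives:
\begin{enumerate}[(i)]
\item $e^{-\la(\beta^0)}$ for subdominant $\la$;
\item on $I_k$, the functions $Z^0-Z^{(k)}$ and $e^{-\al_j(\beta^0)}$ for $j\neq j(k)$;
\item at Kasner times in $(\tau_k,\tau_{k+1})$, the functions $Z^0-K_k$ and $e^{-\al_j(\beta^0)}$ for all $j$;
\item $\EE(Z^0)$, $\HH(Z^0)$ and $\MM(Z^0)$.
\end{enumerate}
\end{proposition}

Lemma \ref{Lem.chain} and Proposition \ref{Prop.leading} are proved in Section \ref{Sec.leading}.

\subsection{The linearized operator}

Let $\mathcal A_{\rm free}$ be the linear vector field $\dot\beta=\frac12G^{-1}\pi$. Let $\mathcal A_{\rm free}+\mathcal W_k$ be the linearization at $Z^{(k)}$ of the right side of \eqref{Eq.wall}. Choose cutoffs $0\leq\chi_k(\tau)\leq1$, supported in the interior of $I_k$ and equal to $1$ on $[s_{k-1}+1,s_k-1]$, with derivatives bounded uniformly in $k$. We define
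\[\mathcal A=\mathcal A_{\rm free}+\sum_k\chi_k\mathcal W_k,\qquad\LL=\pa_\tau-\mathcal A.\]
By Proposition \ref{Prop.leading}, the differential operator $\XX'(Z^0)-\mathcal A$ has coefficients $O(\tau^C\omega)$ on $D_{1/\tau}$. For a large parameter $t$, let
\[\delta=t^{-5},\qquad\Lambda_t=\exp(t^{1/10}).\]

\begin{proposition}\label{Prop.linear}
Let $t\leq\tau\leq\tau'\leq t^2$ and $\delta<r\leq t^{-2}$. If $F$ and $V(\tau')$ are holomorphic on $D_r$, and $F$ is smooth in time, then $\LL V=F$ has a unique solution on $[\tau,\tau']\times D_r$, and
\[\|V(\tau)\|_{r-\delta}\leq\Lambda_t\Big(\|V(\tau')\|_r+\sup_{[\tau,\tau']}\|F\|_r\Big).\]
\end{proposition}

The proof is in Section \ref{Sec.linear}.

\subsection{The approximate solution}

\begin{proposition}\label{Prop.approx}
There is $Z^*$ with $Z^*-Z^0\in\OO_{1/3}$ such that $\EE(Z^*)$, $\HH(Z^*)$ and $\MM(Z^*)$ belong to $\OO_{4/5}$.
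\end{proposition}

This is proved in Section \ref{Sec.approx}. Let $\bg_*=-N^2d\tau^2+g$ be the metric defined by $Z^*$, with the orthonormal frame $E_0=N^{-1}\pa_\tau$, $E_a=e^{\beta^a}e_a$. The functions $e^{\pm\beta^a}$ and their derivatives are $O(\exp(\tau^{1/2+o(1)}))$, so multiplication by them preserves $\OO_{4/5}$. In particular, a tensor has components in $\OO_{4/5}$ in this frame if and only if it does in coordinates. The ADM equations therefore give
\begin{equation}\label{Eq.Ric*}
\Ric(\bg_*)\in\OO_{4/5}.
\end{equation}

\begin{lemma}\label{Lem.frame}
Let $H(\tau)=|w_k|$ on $I_k$. The coefficients of $NE_1,NE_2,NE_3$ belong to $\OO_{1/3}$. If $f$ is $\pa_\tau\log N$, or $N$ times a structure function of the frame $(E_\mu)$, then $f$ is tempered and $|\pa_\tau^if|\leq C_iH^{1+i}$. At Kasner times in $(\tau_k,\tau_{k+1})$ we have
\[N[E_0,E_a]=cw_k^aE_a,\qquad N[E_a,E_b]=0,\]
up to frame components which obey the bounds of $\OO_{1/3}$.
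\end{lemma}

\begin{proof}
For $a<b$, the equation for $n$ says that $\dot\theta^a(e_b)=e^{-2(\beta^b-\beta^a)}P_{ab}$ modulo $\OO_{4/5}$. Hence, modulo $\OO_{4/5}$,
\[N[E_0,E_b]=\dot\beta^bE_b-\sum_{a<b}P_{ab}e^{-(\beta^b-\beta^a)}E_a+(NE_b\log N)E_0.\]
By this formula, \eqref{Eq.gamma} and Proposition \ref{Prop.leading}, each $f$ is, modulo $\OO_{1/3}$, a constant linear combination of the $\dot\beta^a$ and the $W_je^{-\al_j(\beta)}$. On $I_k$ only $j=j(k)$ contributes, and these functions are given by \eqref{Eq.sech} modulo $\OO_{1/3}$. It remains to note that $\dot\sigma_k=c\nu_k\leq CH$, that $|w_{k-1}|$ and $|w_k|$ are comparable, and that $H=\tau^{-1/2+o(1)}$.
\end{proof}

\subsection{Solving the Einstein equations}

\begin{proposition}\label{Prop.exact}
There is a symmetric tensor $h\in\OO_{4/5}$ such that $\bg=\bg_*+h$ solves \eqref{Eq.E} on $(\tau_*,\infty)\times B'$ for some $\tau_*$.
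\end{proposition}

\begin{proposition}\label{Prop.Killing}
This metric has property (iv) of Theorem \ref{Thm.main}.
\end{proposition}

The proofs are in Sections \ref{Sec.exact} and \ref{Sec.Killing}.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{Thm.main}]
Take $\bg$ from Proposition \ref{Prop.exact}. The Iwasawa variables of the data induced on the slices differ from $Z^*$ by an element of $\OO_{4/5}$. So (i) follows from Proposition \ref{Prop.leading} and Lemma \ref{Lem.chain}. At a Kasner time, Lemma \ref{Lem.frame} shows that $N$ times the Weingarten map is $-c\operatorname{diag}(w_k)$ modulo $\OO_{1/3}$. Since $|w_k|=\tau^{-1/2+o(1)}$, we get (ii).

We have $\sum_a\bb^a\geq\sqrt\tau$, so $N\leq\exp(-\kappa\sqrt\tau)$ for some $\kappa>0$. The length of a timelike curve is thus at most $2\int\sup_{B'}N\,d\tau<\infty$. Now let $k$ be one of the infinitely many indices with $j(k+1)=0$, so that $w_k^1=-\nu_{k+1}/2$. By Lemma \ref{Lem.frame}, the frame components of $N^2\Riem$ at $(s_k,x)$ agree, modulo $\OO_{1/3}$, with those of the Kasner metric with $\dot\beta=c(x)w_k$. For that metric the Kretschmann scalar is a sum of squares of components, and
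\[N^2|\Riem_{0101}|=c^2|w_k^1|\,(|w_k|-w_k^1)\geq c^2\nu_{k+1}^2/4.\]
Hence the Kretschmann scalar of $\bg$ on $\{\tau=s_k\}$ is at least $N^{-4}s_k^{-2-o(1)}$. This proves (iii), and (iv) is Proposition \ref{Prop.Killing}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor.main}]
By Lemma \ref{Lem.ae}, almost every $u$ is the initial parameter of an admissible trajectory. Asymmetric data exist by Lemma \ref{Lem.data}. We apply Theorem \ref{Thm.main}.
\end{proof}

\section{The leading order term}\label{Sec.leading}

Throughout this section we use the bounds of Lemma \ref{Lem.billiard}.

\begin{proof}[Proof of Lemma \ref{Lem.chain}]
{\bf Step 1.} The functions $X_k$. The second relation in \eqref{Eq.scatter} has the form
\begin{equation}\label{Eq.rec}
X_{k-1}=X_k-\nu_k\Phi_{j(k)}(x,X_k,\pa X_k,\pa^2X_k).
\end{equation}
It does not involve $d_k$. Choose $r_0$ so that the data are holomorphic on $D_{4r_0}$, with $c$ and the $W_j(X_\infty)$ bounded away from zero there. There are $\varepsilon,M>0$ such that, for $x\in D_{3r_0}$, the three functions $\Phi_j$ are holomorphic, bounded by $M$ and $M$-Lipschitz on the $2$-jets within $\varepsilon$ of that of $X_\infty$.

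Let $r_k=3r_0-\sum_{i>k}i^{-2}$, which exceeds $2r_0$ for large $k$. For a large index $l$, put $X_l^l=X_\infty$ and define $X_k^l$ for $k<l$ by \eqref{Eq.rec}. We claim that, for $k$ above a threshold independent of $l$,
\[\|X_k^l-X_\infty\|_{r_k}\leq M\sum_{i>k}\nu_i\leq\tau_k^{-1/2+o(1)}.\]
Suppose this holds for $k$. By Cauchy's estimate, the $2$-jet of $X_k^l-X_\infty$ on $D_{r_{k-1}}$ is at most $Ck^4\tau_k^{-1/2+o(1)}<\varepsilon$. Then \eqref{Eq.rec} gives the claim for $k-1$. In the same way,
\[\|X_{k-1}^{l+1}-X_{k-1}^l\|_{r_{k-1}}\leq(1+Ck^4\nu_k)\|X_k^{l+1}-X_k^l\|_{r_k}.\]
As $\sum k^4\nu_k<\infty$, we get $\|X_k^{l+1}-X_k^l\|_{r_k}\leq C\nu_{l+1}$. So $X_k=\lim_lX_k^l$ exists on $D_{2r_0}$. It solves \eqref{Eq.rec} and obeys the stated bound.

{\bf Step 2.} The functions $d_k$. Let $\ell_k=\log(\pm W_{j(k)}(X_k)/(2c\nu_k))$, with the sign that makes it real on $B$. It is holomorphic and $O(\log\tau_k)$ on $D_{r_0}$. Since $\bar L_k=R_{j(k)}\bar L_{k-1}$, we have to solve
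\begin{equation}\label{Eq.d}
d_k=R_{j(k)}d_{k-1}+\ell_k\al_{j(k)}^\sharp.
\end{equation}
Write $\bar L_k=\tau w_k+w_k'$. The normalization of $\bb$ shows that $w_k'$ is null and $G(w_k,w_k')=-\frac12$. Let $w_k''$ be a $G$-unit vector orthogonal to both, with signs chosen so that $w_k''=R_{j(k)}w_{k-1}''$. Then
\[|w_k|\leq\tau_k^{-1/2+o(1)},\qquad|w_k'|\leq\tau_k^{1/2+o(1)},\qquad|w_k''|\leq C|w_k||w_k'|\leq\tau_k^{o(1)}.\]
Equation \eqref{Eq.d} is equivalent to
\[G(v_k,d_k)=G(v_{k-1},d_{k-1})+\ell_k\al_{j(k)}(v_k),\qquad v=w,\,w',\,w''.\]
For $v=w$ we sum from infinity and take $G(w_k,d_k)=-\sum_{i>k}\ell_i\nu_i$. For $v=w',w''$ we sum forward from a fixed index. The three sums are bounded by $\tau_k^{-1/2+o(1)}$, $\tau_k^{1/2+o(1)}$ and $\tau_k^{o(1)}$, respectively. The bound on $d_k$ now follows from
\[d_k=-2G(w_k',d_k)w_k-2G(w_k,d_k)w_k'+G(w_k'',d_k)w_k''.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop.leading}]
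Let $\tau\in[s_{k-1}-1,s_k+1]$. On $D_{r_0}$ we have
\[\sigma_k=c\nu_k(\tau-\tau_k)+\ell_k-\al_{j(k)}(d_{k-1})=c\nu_k(\tau-\tau_k)+O(\tau^{o(1)}).\]
This function is real at real points and is bounded by $\tau^{1/2+o(1)}$. Hence $\Im\sigma_k=o(1)$ on the set
\[\Omega_\tau=D_{r_0/2}\cap\{|\Im x|<3/\tau\}.\]
So $Z^{(k)}$ is holomorphic on $\Omega_\tau$, with derivatives bounded by powers of $\tau$. Since
\[\bb=\bar L_{k-1}+\max\{\nu_k(\tau-\tau_k),0\}\,\al_{j(k)}^\sharp,\]
formula \eqref{Eq.bounce} gives $\beta^{(k)}=c\bb+O(\tau^{o(1)})$. Therefore $e^{-\la(\beta^{(k)})}$ is at most $\exp(-\tau^{1/2-o(1)})$ if $\la$ is subdominant, or if $\la=\al_j$ with $j\neq j(k)$.

At Kasner times we have $|\Re\sigma_k|\geq\tau^{9/20-o(1)}$. For $|\tau-s_k|\leq1$, both $|\Re\sigma_k|$ and $|\Re\sigma_{k+1}|$ are at least $\tau^{1/2-o(1)}$. Thus $Z^{(k)}$ and $Z^{(k+1)}$ differ there from $K_k$ by at most $\exp(-\tau^{1/2-o(1)})$. Each derivative costs at most a power of $\tau$. This proves (i)--(iii). By \eqref{Eq.H}, it also shows that $\EE(Z^0)$, $\HH(Z^0)$ and their derivatives are at most $\exp(-\tau^{1/2-o(1)})$ on $\Omega_\tau$.

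We turn to $\MM$. In the state $K_k$ we have $G(w_k,\bar L_k)=-\frac12$, so
\begin{equation}\label{Eq.pidbeta}
\pi\cdot\pa_i\beta=-c\,\pa_ic+2c\,\pa_iG(w_k,d_k)\longrightarrow-c\,\pa_ic.
\end{equation}
Along $\tau=s_k$, the entries $\Pi^a_b$ with $a\leq b$ tend to zero in $C^1$, and $X\to X_\infty$ in $C^1$. By \eqref{Eq.M} and \eqref{Eq.constraint}, $\MM(Z^0(s_k))\to0$ at the real points of $D_{r_0/2}$. We integrate the second identity of \eqref{Eq.Bianchi} from infinity, and find that $|\MM(Z^0)|\leq\exp(-\tau^{1/2-o(1)})$ at these points.

Finally, let $x+iy\in D_{2/\tau}$ with $y\neq0$. Apply the two-constants theorem to $z\mapsto\MM(\tau,x+zy/|y|)$ on the upper half of the disc $|z|<3/\tau$. This function is bounded by a power of $\tau$, and the diameter has harmonic measure bounded below at $z=i|y|$. So the bound $\exp(-\tau^{1/2-o(1)})$ holds on $D_{2/\tau}$. Cauchy's estimate and \eqref{Eq.Bianchi} give the bounds on the derivatives.
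\end{proof}

\section{The linearized operator $\LL$}\label{Sec.linear}

\begin{proof}[Proof of Proposition \ref{Prop.linear}]
We first work on one interval $I_k$, where the system is triangular. Write $\al=\al_{j(k)}$ and $V=(V_\beta,V_\pi,V_X)$.

The frozen components of $V_X$ are obtained by integrating $F$. They determine the variation of $W_{j(k)}$, at the cost of at most one spatial derivative. Next, the functions $y=\al(V_\beta)$ and $z=\frac12\al(G^{-1}V_\pi)$ solve
\begin{equation}\label{Eq.yz}
\dot y=z+f_1,\qquad\dot z=-2\chi_kc^2\nu_k^2\sech^2(\sigma_k)\,y+f_2,
\end{equation}
where $f_1,f_2$ are already known. Once $y$ is found, we obtain $V_\pi$, then $V_\beta$, and then the driven components of $V_X$ by integration. The last step costs at most one more derivative.

To solve \eqref{Eq.yz}, fix $x$ and use $s=\Re\sigma_k$ as the independent variable. It is affine in $\tau$, with slope comparable to $\nu_k$. The homogeneous system becomes $y''=b(s)y$ with $|b(s)|\leq Ce^{-2|s|}$. Apply Gr\"onwall's inequality to $|y|/(1+|s|)$. It shows that the solutions with unit data at $s=0$ grow at most linearly and have bounded derivative. The Wronskian is constant, so the propagator of \eqref{Eq.yz} between any two times of $I_k$ is bounded by a fixed power of $\tau_k$.

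By Cauchy's estimate, we can therefore cross $I_k\cap[\tau,\tau']$ at the price of a factor $t^C$ and a loss $\delta/t$ in the radius. By Lemma \ref{Lem.billiard}, at most $t^{o(1)}$ of the intervals $I_k$ meet $[t,t^2]$. The total factor is $\exp(t^{o(1)})\leq\Lambda_t$, and the total loss is less than $\delta$.
\end{proof}

\section{The approximate solution}\label{Sec.approx}

\begin{proof}[Proof of Proposition \ref{Prop.approx}]
Let $t$ be a large power of $2$. We correct $Z^0$ on the interval $[t,t^2]$, starting from its right end, and use the result only near its left end.

{\bf Step 1.} The corrections. Let $\mathcal N(V)=\XX(Z^0+V)-\XX(Z^0)-\mathcal AV$, so that
\[\EE(Z^0+V)=\EE(Z^0)+\LL V-\mathcal N(V).\]
The field $\XX$ is a polynomial in $Z$, its spatial derivatives and the exponentials in \eqref{Eq.H}. These exponentials are bounded at $Z^0$, and $\XX'(Z^0)-\mathcal A$ has coefficients $O(\tau^C\omega)$. Suppose that $\delta<r\leq t^{-2}$ and $\|V\|_r,\|V'\|_r\leq\exp(-t^{1/3})$. Then, at each time in $[t,t^2]$,
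\begin{equation}\label{Eq.Lip}
\|\mathcal N(V)-\mathcal N(V')\|_{r-\delta}\leq t^Ce^{-t^{1/3}}\|V-V'\|_r\leq\frac1{2\Lambda_t}\|V-V'\|_r.
\end{equation}
Let $V_0=0$, and define
\begin{equation}\label{Eq.iter}
\LL V_{i+1}=\mathcal N(V_i)-\EE(Z^0),\qquad V_{i+1}(t^2)=0,\qquad0\leq i\leq t.
\end{equation}
Since $\omega$ is decreasing, Proposition \ref{Prop.linear} and \eq\eqref{Eq.Lip} give, by induction,
\[\|(V_{i+1}-V_i)(\tau)\|_{t^{-2}-(2i+1)\delta}\leq C2^{-i}\Lambda_t\,\omega(\tau).\]
The smallness needed in \eqref{Eq.Lip} is preserved, because $2C\Lambda_t\omega(t)\leq\exp(-t^{1/3})$. Put $V^t=V_{t+1}$. Then $\EE(Z^0+V^t)=\mathcal N(V_t)-\mathcal N(V_{t+1})$, so on $[t,t^2]$ we have
\begin{equation}\label{Eq.Vt}
\|V^t(\tau)\|_{t^{-2}/2}\leq2C\Lambda_t\,\omega(\tau),\qquad\|\EE(Z^0+V^t)\|_{t^{-2}/2}\leq2^{-t}.
\end{equation}
Spatial derivatives are controlled by Cauchy's estimate. For time derivatives we use \eqref{Eq.iter} and induct on their number, for all $i$ at once. Thus on $[t,t^2]\times\bar B$,
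\begin{equation}\label{Eq.derV}
|\pa_{\tau,x}^sV^t|\leq t^{C_s}\exp(-t^{1/3}),\qquad s\geq0.
\end{equation}

{\bf Step 2.} Comparison of $V^t$ and $V^{2t}$. We use the following elementary fact. If $a(r-2\delta)\leq\frac12a(r)+\eta$ for $2\delta<r\leq t^{-2}/8$, then $t$ iterations give
\begin{equation}\label{Eq.absorb}
a(t^{-2}/16)\leq2\eta+2^{-t}a(t^{-2}/8)
\end{equation}
whenever $a$ is nondecreasing.

Let $a(r)=\sup_{[2t,t^2]}\|V^{2t}-V^t\|_r$. By \eqref{Eq.Vt}, the difference $V^{2t}-V^t$ is at most $C\Lambda_{2t}\exp(-t^{4/5})$ at time $t^2$. It solves
\[\LL(V^{2t}-V^t)=\mathcal N(V^{2t})-\mathcal N(V^t)+O(2^{-t}).\]
By Proposition \ref{Prop.linear} and \eqref{Eq.Lip}, we can apply \eqref{Eq.absorb} with $\eta=C\Lambda_{2t}^2\exp(-t^{4/5})$. Hence
\begin{equation}\label{Eq.compare}
|V^{2t}-V^t|\leq\exp(-t^{4/5}/2)\qquad\text{on }[2t,t^2]\times\bar B.
\end{equation}

{\bf Step 3.} The constraints. Let $a(r)$ and $b(r)$ be the suprema over $[t,t^2]$ of $\|\HH(Z^0+V^t)\|_r$ and $\|\MM(Z^0+V^t)\|_r$. They are bounded by a power of $t$ for $r\leq t^{-2}/8$. At time $t^2$ we have $V^t=0$, so both constraints are $O(\exp(-t^{4/5}))$ there. By \eqref{Eq.gamma}, the coefficients $q^{ij}$ contain only subdominant exponentials. Integrating \eqref{Eq.Bianchi} from $t^2$, we get
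\[a(r-\delta)\leq t^C\big(e^{-t^{4/5}}+\omega(t)b(r)\big),\qquad b(r-\delta)\leq t^C\big(e^{-t^{4/5}}+a(r)\big).\]
So \eqref{Eq.absorb} applies to $a$, with $\eta=t^{C'}\exp(-t^{4/5})$. It follows that
\begin{equation}\label{Eq.HMt}
|\HH(Z^0+V^t)|+|\MM(Z^0+V^t)|\leq\exp(-t^{4/5}/2)\qquad\text{on }[t,t^2]\times\bar B.
\end{equation}

{\bf Step 4.} Gluing. Let $\vartheta_t(\tau)=\vartheta(\tau/t)$ be a dyadic partition of unity, with $\vartheta$ supported in $[1,4]$. We define
\[Z^*=Z^0+\sum_t\vartheta_tV^t.\]
By \eqref{Eq.derV}, $Z^*-Z^0\in\OO_{1/3}$. On $[2t,4t]$ we have $Z^*=Z^0+V^t+\vartheta_{2t}(V^{2t}-V^t)$. The residual in \eqref{Eq.Vt} and the functions in \eqref{Eq.compare} and \eqref{Eq.HMt} are at most $\exp(-t^{4/5}/2)$, and all their derivatives are bounded by powers of $t$. By interpolation, each derivative is at most $t^C\exp(-t^{4/5}/4)$. Therefore $\EE(Z^*)$, $\HH(Z^*)$ and $\MM(Z^*)$ belong to $\OO_{4/5}$.
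\end{proof}

\section{The singular solution of the Einstein equations}\label{Sec.exact}

This section uses only \eqref{Eq.Ric*} and Lemma \ref{Lem.frame}.

\subsection{The equation for the error}

For $\bg=\bg_*+h$, let $\zeta_\mu=\bg_{\mu\la}\bg^{\kappa\nu}(\Gamma-\Gamma_*)^\la_{\kappa\nu}$, where $\Gamma$ and $\Gamma_*$ are the Christoffel symbols of the two metrics. The wave gauge reduction relative to a background metric \cite{CB} is the identity
\[\Ric(\bg)_{\mu\nu}-\nabla_{(\mu}\zeta_{\nu)}=-\tfrac12\bg^{\kappa\la}\nabla^*_\kappa\nabla^*_\la h_{\mu\nu}+\Ric(\bg_*)_{\mu\nu}+\mathcal Q_{\mu\nu}.\]
Here $\mathcal Q$ is a sum of contractions of $\nabla^*h\otimes\nabla^*h$ and of $h\otimes\Riem(\bg_*)$, with coefficients which are smooth in $h$. Fix $\chi\in C_c^\infty(B)$ equal to $1$ near $\bar B'$. We solve the quasilinear wave system
\begin{equation}\label{Eq.reduced}
\Ric(\bg)_{\mu\nu}-\nabla_{(\mu}\zeta_{\nu)}=(1-\chi)\Ric(\bg_*)_{\mu\nu}.
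\end{equation}

Put $\rho=\sqrt\tau$ and $T_\mu=2\rho NE_\mu$. Then $T_0=\pa_\rho$, and $T_1,T_2,T_3$ are spatial vector fields with coefficients in $\OO_{1/3}$. Let $\mathscr B$ be the ring of tempered functions $f$ such that $|\pa_\rho^if|\leq\rho^{o(1)}$ for every $i\geq0$. It contains $\OO_{1/3}$ and is preserved by the $T_\mu$. By Lemma \ref{Lem.frame}, it contains $T_\mu\log(\rho N)$ and $\rho N$ times each connection coefficient of $\bg_*$. It therefore contains the structure functions of $(T_\mu)$ and the frame components of $\rho^2N^2\Riem(\bg_*)$.

We regard $h$ as the matrix of its components in the frame $(E_\mu)$, and let $U=(h,T_0h,T_1h,T_2h,T_3h)$. After multiplication by $\rho^2N^2$, equation \eqref{Eq.reduced} has principal part $\bg^{\mu\nu}T_\mu T_\nu h$. Modulo undifferentiated components of $U$, we can write it as
\begin{align*}
-\bg^{00}T_0(T_0h)&=2\bg^{0a}T_a(T_0h)+\bg^{ab}T_a(T_bh)+\cdots,\\
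\bg^{ab}T_0(T_bh)&=\bg^{ab}T_b(T_0h)+\cdots.
\end{align*}
Thus, for small $h$, the vector $U$ solves a symmetric hyperbolic system
\begin{equation}\label{Eq.U}
A^0(h)\pa_\rho U=A^a(h)T_aU+\mathcal F(\rho,x,U)+F.
\end{equation}
Here $A^0(0)$ is the identity, and $F\in\OO_{4/5}$ is supported in $\operatorname{supp}\chi$. The term $\mathcal F$ is a finite sum of elements of $\mathscr B$, each multiplied by a smooth function of $U$ which vanishes at $0$.

\subsection{The energy estimate and the limit}

\begin{proof}[Proof of Proposition \ref{Prop.exact}]
{\bf Step 1.} A priori bounds. Let $\rho_*$ be large and $\rho'>\rho_*$. We solve \eqref{Eq.reduced} toward smaller $\rho$, with zero Cauchy data for $h$ at $\rho'$. We use the standard local theory: a smooth solution exists, and it continues while $h$ stays small and its Sobolev norms stay bounded. Consider an interval $[\rho'',\rho']\subset[\rho_*,\rho']$ on which
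\begin{equation}\label{Eq.boot}
\|U(\rho)\|_{W^{1,\infty}}\leq e^{-\rho}.
\end{equation}
The speed of propagation in $x$ is then at most $v(\rho)=\exp(-\sqrt\rho)$, which is integrable. For large $\rho_*$, the support of $h$ therefore stays in a fixed compact subset of $B$.

Let $\mathsf E_s^2=\sum_{|\mathbf a|\leq s}\int\langle A^0\pa_x^{\mathbf a}U,\pa_x^{\mathbf a}U\rangle\,dx$ and $\mathsf E_{-1}=0$. Multiply \eqref{Eq.U} by $(A^0)^{-1}$, differentiate, and use the symmetry of the $A^\mu$. The linear terms with $s$ derivatives of $U$ have coefficients of size $\rho^{o(1)}$. The linear terms in which a derivative falls on an element of $\mathscr B$ have at most $s-1$ derivatives of $U$. By Moser's inequalities and \eqref{Eq.boot}, the nonlinear terms contribute at most $C_s\rho^{C_s}e^{-\rho}\mathsf E_s$. Hence
\begin{equation}\label{Eq.energy}
-\frac{d}{d\rho}\mathsf E_s\leq C_s\rho^{1/10}\mathsf E_s+C_s\rho^{C_s}\mathsf E_{s-1}+C_s\|F\|_{C^s}.
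\end{equation}
The Gr\"onwall factor is at most $\exp(C_s\rho^{11/10})$, while $\|F\|_{C^s}=O(\exp(-\rho^b))$ for every $b<8/5$. By induction on $s$,
\begin{equation}\label{Eq.flat}
\mathsf E_s(\rho)\leq C_{s,b}\exp(-\rho^b)\qquad\text{for all }s\geq0,\ b<8/5.
\end{equation}
The constants do not depend on $\rho_*$, $\rho'$ or $\rho''$.

{\bf Step 2.} The limit. For large $\rho_*$, estimate \eqref{Eq.flat} with $s=3$ and $b=3/2$ improves \eqref{Eq.boot} by a factor $\frac12$. So the solution exists on $[\rho_*,\rho']$ and satisfies \eqref{Eq.flat}. The equation gives the same bounds for time derivatives. Letting $\rho'\to\infty$ along a subsequence, we obtain a smooth solution $h\in\OO_{4/5}$ of \eqref{Eq.reduced} on $[\rho_*,\infty)\times B$.

{\bf Step 3.} The gauge condition. Where $\chi=1$, equation \eqref{Eq.reduced} and the Bianchi identity give $\Box_{\bg}\zeta_\mu+\Ric(\bg)_\mu{}^\nu\zeta_\nu=0$. Thus $U'=(\zeta,T_\mu\zeta)\in\OO_{4/5}$ solves a linear homogeneous system of the form \eqref{Eq.U}. Let $x_0$ be the center of $B$, and put
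\[\psi(\rho,x)=\psi_0\Big(|x-x_0|+\int_\rho^\infty v\Big).\]
Here $\psi_0\geq0$ is smooth and nonincreasing. For large $\rho_*$ we can choose it so that $\psi=1$ on $B'$ and $\chi=1$ near the support of $\psi$. Since $\pa_\rho\psi=v|\nabla\psi|$, the function $e(\rho)=\int\psi\langle A^0U',U'\rangle\,dx$ satisfies $e'\geq-C\rho^{1/10}e$. Hence
\[e(\rho)\leq\exp(C\rho'^{\,11/10})\,e(\rho')\longrightarrow0\qquad\text{as }\rho'\to\infty.\]
So $\zeta=0$ on $[\rho_*,\infty)\times B'$, and $\Ric(\bg)=0$ there.
\end{proof}

\section{Absence of Killing fields}\label{Sec.Killing}

\begin{proof}[Proof of Proposition \ref{Prop.Killing}]
Suppose that $\mathbf K\neq0$ is such a Killing field. After shrinking its domain, we may assume that it is smooth on $[\tau',\infty)\times\bar B''$. Its $1$-jet vanishes nowhere. By \eqref{Eq.adm}, there are $\kappa>0$ and a sequence of times $\tau\to\infty$ at which all $\al_j(\bb)\geq\kappa\sqrt\tau$. At these times $|\bb|\leq C\sqrt\tau$ by \eqref{Eq.size}, and they are Kasner times. All limits below are taken along this sequence, and all norms are over $B''$.

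{\bf Step 1.} The size of $\mathbf K$. The second derivatives $\nabla\nabla\mathbf K$ are a contraction of $\Riem\otimes\mathbf K$. This gives a linear ODE in $\tau$, with tempered coefficients, for the frame components $J$ of $(\mathbf K,N\nabla\mathbf K)$. By Lemma \ref{Lem.frame}, $N^2\Riem=O(H^2)$. So $H|\mathbf K|+N|\nabla\mathbf K|$ changes on $I_k$ by at most a factor $\exp(C\int_{I_k}H)$, and $H$ changes by a bounded factor from one interval to the next. Also $\int^\tau H\leq C\sum_a\bb^a(\tau)$, and there are at most $\tau^{o(1)}$ intervals before time $\tau$. We apply this to the ODE and to its $x$-derivatives, and obtain along our sequence
\begin{equation}\label{Eq.J}
|J|\geq e^{-C\sqrt\tau},\qquad|\pa_x^sJ|\leq C_se^{C\sqrt\tau},
\end{equation}
where $C$ is independent of $s$.

Now let $Z$ denote the exact data induced by $\bg$ on the slice. Decompose $\mathbf K$ into its normal component $\xi\sqrt{\det g}$ and its tangential part $Y$. Since $\mathbf K$ is Killing, the Hamiltonian vector field of $\int(\xi\HH+\MM_iY^i)\,dx$ vanishes at $Z$ \cite{Moncrief}. Its $\beta$-components read
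\begin{equation}\label{Eq.KID}
\tfrac12\xi\,(G^{-1}\pi)^a+Y(\beta^a)-(\mathcal L_Y\theta^a)(e_a)=0,\qquad a=1,2,3.
\end{equation}
Summing over $a$, we get $\|\xi\|_{H^s}\leq\tau^{C_s}\|Y\|_{H^{s+1}}$. As $\nabla\mathbf K$ is antisymmetric, $J$ is determined by $(\xi,Y)$ and their first spatial derivatives. So \eqref{Eq.J} gives $\|Y\|_{H^2}\geq e^{-C\sqrt\tau}$ and $\|Y\|_{H^s}\leq C_se^{C\sqrt\tau}$, with a larger $C$ which is still independent of $s$. By interpolation, first $\|Y\|_{L^2}\geq e^{-C'\sqrt\tau}$, and then
\[\|(\xi,Y)\|_{H^s}\leq e^{o(\sqrt\tau)}\|Y\|_{L^2}\qquad\text{for every }s.\]
On each slice we now normalize $(\xi,Y)$ so that $\|Y\|_{L^2}=1$.

{\bf Step 2.} Compactness. Consider how the vanishing vector field acts on $\Pi$. The term $\int\MM_iY^i$ contributes $\mathcal L_Y\Pi$, where $\Pi$ is regarded as a density. The kinetic part of $\int\xi\HH$ is an invariant polynomial of $\Pi$, and contributes zero. The curvature part changes only $\pi$ and $m$. It does so by differential operators in $\xi$ whose coefficients contain $e^{-2\al_0(\beta)}$ or a subdominant exponential. Hence, for some $\kappa'>0$ and every $s$,
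\[\|\mathcal L_Y\Pi\|_{H^s}=O(e^{-\kappa'\sqrt\tau}).\]
For $\tau\in(\tau_k,\tau_{k+1})$, define the density $\mu=\tr\Pi/(4|w_k|)$ and the endomorphism field $A=\Pi/\mu$. Then $\mathcal L_Y\mu$ and $\mathcal L_YA$ tend to zero in every $H^s$. By Proposition \ref{Prop.leading} and Lemma \ref{Lem.chain}, we have in $C^\infty$
\[\mu\to c,\qquad A\to A_\infty=c^{-1}\sum_{a<b}P_{ab}\,e_b\otimes\theta^a,\]
where the limits are formed with the asymptotic data.

Let $\mathsf N(f,f')=[Af,Af']-A[Af,f']-A[f,Af']+A^2[f,f']$ be the Nijenhuis tensor of $A$. Let $Q^{ij}$ be the symmetric part of $\mu^{-1}\epsilon^{ilm}\mathsf N^j_{lm}$. It depends naturally on $(A,\mu)$, so $\mathcal L_YQ\to0$ in $L^2$.

We claim that the limit $Q_\infty$ is nondegenerate. Since $P_{12}P_{23}\neq0$, the fields $f_1=e_1$, $f_2=A_\infty f_1$, $f_3=A_\infty f_2$ form a frame, and $A_\infty f_3=0$. Since $W_0\neq0$, we have $[f_2,f_3]=\gamma f_1$ modulo $f_2,f_3$, with $\gamma\neq0$. For $A_\infty$ we find
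\begin{gather*}
\mathsf N(f_2,f_3)=\gamma f_3,\qquad\mathsf N(f_3,f_1)=\gamma f_2\ \ (\mathrm{mod}\ f_3),\\
\mathsf N(f_1,f_2)=\gamma f_1\ \ (\mathrm{mod}\ f_2,f_3).
\end{gather*}
In this frame, therefore, $Q_\infty^{11}=Q_\infty^{12}=0$ and $Q_\infty^{13}=Q_\infty^{22}\neq0$. This proves the claim.

Up to sign and to terms of order zero, $\mathcal L_YQ$ with lowered indices is the symmetrized gradient of the one-form $Q^{-1}Y$. By Korn's inequality, $Y$ is bounded in $H^1$. A subsequence converges in $L^2$, and weakly in $H^1$, to some $Y_\infty\neq0$. This limit is a Killing field of $Q_\infty$, so it is smooth. It preserves $A_\infty$ and $c\,dx$.

{\bf Step 3.} The contradiction. Multiply \eqref{Eq.KID} by $\pi_a$ and sum over $a$. The first term tends to zero, because $G^{-1}(\pi,\pi)=O(\exp(-\tau^{1/4}))$ and $\|\xi\|_{L^2}\leq\tau^C$. The third tends to zero because $\pi\to0$. By \eqref{Eq.pidbeta}, we get $Y_\infty(c)=0$, and hence $\dv Y_\infty=0$.

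The field $Y_\infty$ also preserves the kernel of $A_\infty$, which is spanned by $e_3$. So it commutes with $S=e_3/e_3(c)$. It follows that $Y_\infty$ annihilates $c$, $\dv S$ and $S(\dv S)$. By \eqref{Eq.asym} and analyticity, the differentials of these functions are independent on a dense set. Thus $Y_\infty=0$, which is a contradiction.
\end{proof}

\appendix
\section{The billiard}

The chamber meets the hyperboloid $\{G=-1\}$ in a hyperbolic triangle of finite area, with angles $\pi/2$, $\pi/3$ and $0$. The cusp lies between the walls $\al_0=0$ and $\al_1=0$. The curve $y=\bb/\sqrt\tau$ is a geodesic billiard path in this triangle, with arc length $\frac12\log\tau$. Conversely, every such path which avoids the vertices gives a trajectory. If $y'$ is its unit tangent vector, then $\dot\bb=(y+y')/(2\sqrt\tau)$.

\begin{lemma}\label{Lem.billiard}
An admissible trajectory hits the wall $\al_0=0$ infinitely often. It satisfies $|\bb|\leq\tau^{1/2+o(1)}$ and
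\[\tau_{k+1}-\tau_k=\tau_k^{1+o(1)},\qquad k\leq\tau_k^{o(1)},\qquad\nu_k=\tau_k^{-1/2+o(1)},\qquad|w_k|=\tau_k^{-1/2+o(1)}.\]
Moreover, $\sum_{i\geq k}\nu_i\log\tau_i\leq\tau_k^{-1/2+o(1)}$. On $[s_{k-1}-1,s_k+1]$ we have $\al_j(\bb)\geq\tau^{1/2-o(1)}$ for $j\neq j(k)$.
\end{lemma}

\begin{proof}
In the chamber, $\tau=2(\bb^1\bb^2+\bb^1\bb^3+\bb^2\bb^3)\geq2\bb^3(\al_0+\al_1)(\bb)$. Since $|y'|\leq C|y|$, we get
\begin{equation}\label{Eq.size}
|\bb|\leq\frac{\tau}{(\al_0+\al_1)(\bb)},\qquad|\dot\bb|\leq\frac{C|\bb|}\tau.
\end{equation}
This gives the upper bounds on $|\bb|$, $|w_k|$ and $\nu_k$. It also shows that $y(\tau)$ is within hyperbolic distance $o(\log\tau)$ of a fixed point. A free flight from time $\tau_k$ to time $\tau$ has length $\frac12\log(\tau/\tau_k)$. So the collisions do not stop, and $\tau_{k+1}\leq\tau_k^{1+o(1)}$.

Consecutive collisions occur on different walls. Hence, by \eqref{Eq.adm}, both $\nu_k(\tau_{k+1}-\tau_k)$ and $\nu_{k+1}(\tau_{k+1}-\tau_k)$ are at least $\tau_k^{1/2-o(1)}$. This gives the lower bounds on $\tau_{k+1}-\tau_k$, $\nu_k$ and $|w_k|$. Each interval $[\tau,2\tau]$ thus contains at most $\tau^{o(1)}$ collisions, and the bounds on $k$ and on the sum follow.

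For $j\neq j(k)$, the function $\al_j(\bb)$ is at least $\tau_k^{1/2-o(1)}$ at $\tau_k$. It is affine and nonnegative on $[\tau_{k-1},\tau_k]$ and on $[\tau_k,\tau_{k+1}]$, which gives the last assertion. Finally, $R_1$ and $R_2$ preserve $|w_k|$, whereas $|w_k|\to0$. So $R_0$ occurs infinitely often.
\end{proof}

\begin{lemma}\label{Lem.ae}
Almost every billiard path, with respect to the Liouville measure, gives an admissible trajectory. Almost every $u>1$ is the initial Kasner parameter of such a trajectory.
\end{lemma}

\begin{proof}
Let $f(y)=\min_{i\neq j}(\al_i+\al_j)(y)$. For small $\varepsilon$, the set $\{f<\varepsilon\}$ lies in the union of two discs of radius $C\varepsilon$ about the finite vertices and of the cusp region $\{\al_0+\al_1<\varepsilon\}$. This region has area $O(\varepsilon)$. The function $\log(\al_0+\al_1)$ is a Busemann function, so it is $1$-Lipschitz. Hence the initial conditions whose path meets $\{f<\varepsilon\}$ within unit length have measure $O(\varepsilon)$.

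The Liouville measure is finite and invariant. We take $\varepsilon=i^{-2}$ on the $i$-th unit of length and apply the Borel--Cantelli lemma. Almost surely, $f(y(\tau))\geq(\log\tau)^{-2}$ for large $\tau$. This is the first condition in \eqref{Eq.adm}, and the second follows from Poincar\'e recurrence.

By Fubini's theorem, there is a starting point for which almost every direction is admissible. The map from $y'$ to the null ray through $y+y'$ is a diffeomorphism of circles, and $u$ is a piecewise smooth coordinate on the latter.
\end{proof}

\section{The asymptotic constraints}

\begin{lemma}\label{Lem.data}
Let $n$ and $c$ be analytic near $0$, with $c>0$, $W_0\neq0$ and $e_3(c)\neq0$ at $0$. Then they can be completed to asymptotic data on a ball about $0$. Asymmetric data exist.
\end{lemma}

\begin{proof}
The equations \eqref{Eq.constraint} for $i=3$ and $i=2$ are
\[W_0P_{12}=-c\,e_3(c),\qquad W_0P_{13}=\dv(P_{23}e_3)-P_{23}\,d\theta^2(e_2,e_3)+c\,e_2(c).\]
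The first determines $P_{12}\neq0$, and the second expresses $P_{13}$ through $P_{23}$. The equation for $i=1$ then becomes a linear second order ODE for $P_{23}$ along $e_3$, with leading term $-W_0^{-1}e_3e_3P_{23}$. We solve it with analytic Cauchy data on $\{x^3=0\}$ such that $P_{23}(0)\neq0$.

For an asymmetric example, take
\[c=1+x^3,\qquad n_1=x^3,\qquad n_2=0,\qquad n_3=-\tfrac12(x^1)^2-x^1x^2x^3.\]
Then $W_0(0)=-1$ and $S=e_3=\pa_3-n_3\pa_1$. We find $\dv S=x^1+x^2x^3$ and $S(\dv S)=x^2-n_3$. The three differentials in \eqref{Eq.asym} equal $dx^3,dx^1,dx^2$ at $0$.
\end{proof}

\end{document}
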